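\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{table}{section}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bq}{/\!\!/}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}

\title{Gromov's Betti number bound for elliptic manifolds in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed simply connected manifold $M$ is called elliptic over a field $\F$ if the Betti numbers of its loop space over $\F$ grow at most polynomially. We show that if such a manifold has dimension $n$, then $\dim H^\ast(M;\F)\leq (7/2)^{n/2}$. Hence, for simply connected manifolds and over every field, Bott's ellipticity conjecture implies Gromov's conjecture that a non-negatively curved $n$-manifold has total Betti number at most $2^n$. This implication was known over $\Q$. As an application, we establish Gromov's bound, with arbitrary field coefficients, for all simply connected biquotients and cohomogeneity one manifolds.
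\end{abstract}

\section{Introduction}

Gromov \cite{Gr} proved that the total Betti number of a closed $n$-manifold of non-negative sectional curvature, with coefficients in any field, is bounded by a constant depending only on $n$. He conjectured that the best constant is $2^n$, the value attained by the torus. This remains open; see \cite{Wi}, and \cite{Wie} for recent related work. A second conjecture, attributed to Bott, predicts that such a manifold is elliptic whenever it is simply connected \cite{GH,Wi}.

Here, a simply connected space $X$ with the homotopy type of a finite complex is called \textit{$\F$-elliptic} if $\sum_{i\leq N}\dim H_i(\Omega X;\F)$ is bounded by a polynomial in $N$. Over $\Q$, the work of Friedlander and Halperin \cite{FH} shows that an elliptic $n$-manifold has total Betti number at most $2^n$; see also the refinements of Pavlov \cite{Pa}. Thus, Bott's conjecture implies Gromov's for the rational Betti numbers of simply connected manifolds.

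Both conjectures concern all fields, but this argument depends on Sullivan models. Substitutes for these exist at primes which are large compared to the dimension \cite{An,Ha}, and not at small primes. For arbitrary $p$, F\'elix, Halperin, and Thomas \cite{FHT1,FHT2} determined the structure of the loop space homology of an $\F_p$-elliptic space and proved that the space satisfies Poincar\'e duality. As far as we know, however, no bound on its mod $p$ Betti numbers in terms of the dimension alone has been obtained. Our first theorem gives one which is stronger than Gromov's.

\begin{theorem}\label{main}
Let $\F$ be any field, and suppose $M$ is a closed simply connected $\F$-elliptic manifold of dimension $n\geq 2$. Then
$$\sum_i \dim H^i(M;\F)\leq \left(\frac72\right)^{n/2}<2^n.$$
\end{theorem}

In particular, a simply connected manifold which satisfies Bott's conjecture over $\F$ also satisfies Gromov's conjecture over $\F$.

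Theorem \ref{main} follows from an estimate in which the dimension plays no role. We write $P_X(t)=\sum_i \dim H^i(X;\F)\,t^i$, and we let $\cat X$ denote the Lusternik--Schnirelmann category, normalized to vanish on a point.

\begin{theorem}\label{series}
Let $\F$ be any field, and suppose $X$ is $\F$-elliptic. Then

(a) $\dim H^2(X;\F)\leq \cat X$, and

(b) for $0<t<1$ we have $P_X(t)\leq K(t)^{\cat X}$, where
$$K(t)=\frac{1}{(1-t^2)(1-t^3)}\prod_{j\geq 1}\frac{1}{1-t^{2^j+1}}.$$
\end{theorem}

Products of $2$-spheres show that (a) is sharp. For the standard sources of non-negatively curved examples, we obtain Gromov's bound unconditionally.

\begin{theorem}\label{examples}
Let $\F$ be any field and let $M$ be a closed simply connected manifold of dimension $n\geq 2$. Then $\sum_i\dim H^i(M;\F)\leq 2^n$ in each of the following cases:

(1) $M$ is a biquotient,

(2) $M$ is obtained by gluing, along their boundaries, two disk bundles of rank at least $2$ over connected biquotients.
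\end{theorem}

Case (2) covers all simply connected cohomogeneity one manifolds, since these have no exceptional orbits \cite{GWZ}. It includes the non-negatively curved manifolds of this type found by Grove and Ziller \cite{GZ}, as well as the $7$-manifolds of Goette, Kerin, and Shankar \cite{GKS}. We refer to \cite{DGK} for more on such decompositions.

We do not prove Gromov's conjecture in general, and we make no claim about manifolds with non-trivial fundamental group. We also do not expect the constant $7/2$ to be optimal: products of $2$-spheres suggest the value $2$.

Our approach shares the idea of counting degrees with DeVito's classification of rationally $4$-periodic biquotients \cite{DeV}. There, a biquotient $G\bq H$ is controlled by the degrees of $G$ and $H$ which fail to cancel. Totaro's theorem \cite{To} and the Friedlander--Halperin inequalities limit this list of degrees, and the list in turn limits the topology. We run analogous bookkeeping in characteristic $p$, with no Lie groups present. The degrees are read off from $H_\ast(\Omega X;\F_p)$, and the cancellation is performed by the Bockstein spectral sequence. By Browder's method of biprimitive forms \cite{Br2}, each cancellation consumes an even degree and moves an odd degree upward. An odd degree can therefore disappear only by consuming an infinite progression of even degrees, and the depth theorem of \cite{FHLT} bounds the number of such progressions.

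Section \ref{background} collects the results we quote and introduces the degrees of a Hopf algebra. In Section \ref{compare}, we compare the mod $p$ degrees with the rational ones; see Propositions \ref{monotone} and \ref{cost}. The three theorems are proved in Section \ref{bounds}.

\section{Background}\label{background}

This section reviews the two tools we need, rational homotopy theory and the structure of loop space homology. Betti numbers depend only on the characteristic of the field, so we always take $\F=\Q$ or $\F=\F_p$.

\subsection{Rational homotopy theory}

Suppose $X$ is $\F$-elliptic. By universal coefficients, $H_\ast(\Omega X;\Q)$ has polynomial growth. The rational dichotomy \cite[Section 33]{FHT3} then shows that $\pi_\ast(X)\otimes\Q$ is finite dimensional. Choose a homogeneous basis, whose elements lie in dimensions
$$2a_1\geq \dots\geq 2a_q\quad\text{and}\quad 2b_1-1\geq\dots\geq 2b_s-1.$$
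Since $X$ is simply connected, $a_i\geq 1$ and $b_j\geq 2$.

\begin{theorem}\label{fh}\cite{FH}, \cite[Section 32]{FHT3}
We have $q\leq s\leq \cat X$, and $b_i\geq 2a_i$ for $1\leq i\leq q$.
\end{theorem}

By the Milnor--Moore theorem \cite{MM}, the rational Poincar\'e series of $\Omega X$ is
\begin{equation}\label{ratloop}
\prod_{i=1}^q(1+t^{2a_i-1})\prod_{j=1}^s\frac{1}{1-t^{2b_j-2}}.
\end{equation}
We will also use the standard fact that a simply connected CW complex of dimension $n$ has category at most $n/2$ \cite[Section 27]{FHT3}.

\subsection{Hopf algebras and their degrees}

Fix a prime $p$. All Hopf algebras are over $\F_p$ and are graded, connected, of finite type, associative, and coassociative. The words commutative and central are meant in the graded sense. We write $P_A(t)$ for the Poincar\'e series of $A$, and $T_A(t)$ for that of $\Tor^A(\F_p,\F_p)$ with respect to total degree.

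For $d\geq 1$, set
$$\pi_d(t)=\begin{cases}1+t^d & d\text{ odd,}\\ 1+t^d+\dots+t^{(p-1)d} & d\text{ even.}\end{cases}$$
Every integral power series with constant term $1$ has a unique expression $\prod_d\pi_d(t)^{e_d}$ with $e_d\in\Z$. The exponents $e_1,\dots,e_N$ depend only on the series modulo $t^{N+1}$. We denote the exponents of $P_A$ by $e_d(A)$. When they are non-negative, we call the list which contains each $d$ exactly $e_d(A)$ times the list of \textit{degrees} of $A$. Sums and products over such a list are taken with multiplicity.

Table \ref{table:degrees} records the Hopf algebras generated by one primitive element $z$, where $d=|z|$.

\begin{table}[h]
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Algebra $C$ & Restriction & Degrees & $T_C(t)$\\
\hline\hline
$\Lambda(z)$ & $p$ and $d$ odd & $d$ & $1/(1-t^{d+1})$\\
$\F_p[z]/(z^{p^a})$ & $pd$ even, $a\geq1$ & $d,pd,\dots,p^{a-1}d$ & $(1+t^{d+1})/(1-t^{p^ad+2})$\\
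$\F_p[z]$ & $pd$ even & $d,pd,p^2d,\dots$ & $1+t^{d+1}$\\
\hline
\end{tabular}
\caption{Degrees of monogenic Hopf algebras}\label{table:degrees}
\end{center}
\end{table}

The \textit{depth} of $A$ is the least $i$ for which $\Ext^i_A(\F_p,A)\neq0$. A cocommutative Hopf algebra $A$ is \textit{nilpotent} if there are normal sub Hopf algebras $\F_p=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_k=A$ with each $Z_i\bq Z_{i-1}$ central in $A\bq Z_{i-1}$. We rely on the following two results.

\begin{theorem}\label{depth}\cite{FHLT}
If $X$ is simply connected with homology of finite type, then $\depth H_\ast(\Omega X;\F_p)\leq\cat X$.
\end{theorem}

\begin{theorem}\label{nilp}\cite{FHT1}
A cocommutative Hopf algebra of finite depth and polynomial growth is nilpotent and left noetherian.
\end{theorem}

The next proposition puts them in the form we need. Part (1) is essentially contained in \cite{FHT1,FHT2}.

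\begin{proposition}\label{structure}
Suppose $X$ is $\F_p$-elliptic, and let $A=H_\ast(\Omega X;\F_p)$.

(1) The list $D_p$ of degrees of $A$ consists of a finite list together with $r$ infinite progressions $d,pd,p^2d,\dots$, where $r\leq\cat X$.

(2) For $0<t<1$, we have $P_X(t)\leq\prod_{d\in D_p}(1-t^{d+1})^{-1}$.
\end{proposition}

\begin{proof}
By Theorems \ref{depth} and \ref{nilp}, $A$ is nilpotent and left noetherian. Let $\bar A\neq\F_p$ be a quotient Hopf algebra of $A$. The first $Z_i$ with non-trivial image in $\bar A$ has central image, and an element of least positive degree in this image is primitive. Hence $\bar A$ contains a central sub Hopf algebra from Table \ref{table:degrees}.

Starting with $A_0=A$, choose such a $C_i\subseteq A_i$ and put $A_{i+1}=A_i\bq C_i$. The kernels of the maps $A\rightarrow A_i$ increase strictly, so $A_\ell=\F_p$ for some $\ell$. Since $A_i$ is free over $C_i$ \cite[Theorem 4.4]{MM}, we have $P_A=\prod_iP_{C_i}$. Thus $D_p$ is the union of the lists of degrees of the $C_i$. It has the form stated in (1), with $r$ the number of polynomial algebras among the $C_i$.

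To bound $r$, consider the change of rings spectral sequence \cite[Chapter XVI]{CE}
$$\Ext_{A_{i+1}}\bigl(\F_p,\Ext_{C_i}(\F_p,A_i)\bigr)\Rightarrow\Ext_{A_i}(\F_p,A_i).$$
Let $z$ generate $C_i$. If $C_i$ is polynomial, then $\Ext_{C_i}(\F_p,A_i)$ is concentrated in homological degree $1$, where it equals $A_i/zA_i$. If $z$ has finite height $h$, it is concentrated in homological degree $0$, where it equals $z^{h-1}A_i$. As $z$ is central, in both cases this is a free $A_{i+1}$-module of rank one. So $\depth A_i-\depth A_{i+1}$ is $1$ in the first case and $0$ in the second. Therefore $r=\depth A\leq\cat X$.

For (2), the bar spectral sequence $\Tor^A(\F_p,\F_p)\Rightarrow H_\ast(X;\F_p)$ \cite{RS} gives $P_X(t)\leq T_A(t)$. The change of rings spectral sequence for $\Tor$ gives $T_{A_i}(t)\leq T_{C_i}(t)T_{A_{i+1}}(t)$. Finally, each entry in the last column of Table \ref{table:degrees} is at most
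$$\frac{1+t^{d+1}}{1-t^{2d+2}}=\frac{1}{1-t^{d+1}},$$
and $d$ is one of the degrees of the algebra in that row.
\end{proof}

\section{Comparison of mod $p$ and rational degrees}\label{compare}

Proposition \ref{structure} bounds the number of infinite progressions in $D_p$, but it says nothing about the length of the remaining finite list. In this section, we control the whole list. In Subsection \ref{dha}, we determine how degrees change on passing to homology. In Subsection \ref{counting}, we apply this to the Bockstein spectral sequence.

\subsection{Differential Hopf algebras}\label{dha}

A \textit{differential Hopf algebra} is a Hopf algebra $A$ with a differential $\partial$, of degree $1$ or $-1$, for which the structure maps are chain maps. Its homology $H(A)$ is again a Hopf algebra.

We call a function $\psi$ from the positive integers to $\mathbb{R}$ \textit{admissible} if it has finite support and
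\begin{equation}\label{adm}
\psi(m)+\psi(d)\leq\psi\bigl(m+(p-1)d\bigr)
\end{equation}
whenever $m$ is odd, $d$ is even, and $|m-d|=1$. We put $\psi(A)=\sum_de_d(A)\psi(d)$. This number depends only on the dimensions of $A$ in a bounded range of degrees, and it is unchanged when $A$ is replaced by its dual.

The proof of the next proposition follows Browder's construction of biprimitive forms \cite{Br2}.

\begin{proposition}\label{monotone}
If $\psi$ is admissible and $A$ is a differential Hopf algebra, then $\psi(A)\leq\psi(H(A))$.
\end{proposition}

\begin{proof}
For a positively graded vector space $V$ of finite type, let $S(V)$ be the free commutative algebra on $V$ modulo the $p$th powers of the elements of $V$. We make it a Hopf algebra by declaring $V$ to be primitive. Its space of primitives is then exactly $V$, and its degrees are the degrees of a basis of $V$. We call such a Hopf algebra \textit{biprimitive}.

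First, assume $A=S(V)$. The differential preserves the primitives, so $V$ has a basis consisting of cycles and of pairs $v,\partial v$. Accordingly, $A$ is a tensor product of differential Hopf algebras of two kinds. Those of the first kind have one generator and zero differential. Those of the second kind have the form $\Lambda(x)\otimes\F_p[y]/(y^p)$, where $|x|=m$ is odd, $|y|=d$ is even, and either $\partial x=y$ or $\partial y=x$.

In the first of these two cases $\partial(xy^j)=y^{j+1}$, and in the second $\partial(y^j)=jxy^{j-1}$. Either way, the homology is the exterior algebra on the class of $xy^{p-1}$. This class is primitive and has the odd degree $m+(p-1)d$. By the K\"unneth theorem, $H(A)$ is biprimitive, and its degrees are obtained from those of $A$ by replacing some pairs $m,d$ with $m+(p-1)d$. So the proposition follows from \eqref{adm} in this case.

For the remaining cases, we filter $A$ by the powers of its augmentation ideal $I$. This filtration is finite in each degree and is compatible with the product, coproduct, and differential. It gives a spectral sequence of differential Hopf algebras $E_0,E_1,\dots$ in which $E_0$ is generated by the primitive subspace $I/I^2$. The term $E_0$ has the same Poincar\'e series as $A$. In any bounded range of degrees, $E_k$ has the same dimensions as $H(A)$ once $k$ is large. It is therefore enough to show that $\psi(E_k)\leq\psi(E_{k+1})$ for every $k$.

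Next, assume $A$ is commutative and the $p$th power of every element of $I$ vanishes. Then there is a surjection of Hopf algebras $S(I/I^2)\rightarrow E_0$. It is injective on primitives, hence injective \cite[Proposition 3.9]{MM}. So $E_0$ is biprimitive. By the first case and induction, every $E_k$ is biprimitive and $\psi(E_k)\leq\psi(E_{k+1})$.

Finally, let $A$ be arbitrary. Since $E_0$ is primitively generated, its dual $E_0^\ast$ is commutative and has vanishing $p$th powers in positive degrees \cite[Proposition 4.20]{MM}. These two properties pass to homology, so they hold for every $E_k^\ast$. The second case, applied to $E_k^\ast$, gives $\psi(E_k)\leq\psi(E_{k+1})$.
\end{proof}

\subsection{Counting degrees}\label{counting}

For the rest of this section, $X$ is $\F_p$-elliptic, and $D_p$ and $r$ are as in Proposition \ref{structure}. Let $D_0$ be the list obtained by factoring the rational series \eqref{ratloop} into the polynomials $\pi_d$. Thus $D_0$ consists of the $q$ odd numbers $2a_i-1$ and the $s$ progressions of even numbers
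$$2b_j-2,\quad p(2b_j-2),\quad p^2(2b_j-2),\quad\dots.$$

The mod $p$ Bockstein spectral sequence of $\Omega X$ is a spectral sequence of differential Hopf algebras \cite{Br1}. It begins with $H_\ast(\Omega X;\F_p)$. Because the integral homology of $\Omega X$ has finite type, it stabilizes in each degree at $(H_\ast(\Omega X;\Z)/\text{torsion})\otimes\F_p$, whose Poincar\'e series is \eqref{ratloop}. Applying Proposition \ref{monotone} to each page, we find that
\begin{equation}\label{key}
\sum_{d\in D_p}\psi(d)\leq\sum_{d\in D_0}\psi(d)\qquad\text{for every admissible }\psi.
\end{equation}

As an illustration, take $X=SU(3)/SO(3)$ and $p=2$. Here $D_2$ is $1,2,2,4,4,8,8,\dots$ and $D_0$ is $4,8,16,\dots$. The two lists are related by the infinite sequence of replacements $\{1,2\}\mapsto3$, $\{3,2\}\mapsto5$, $\{5,4\}\mapsto9$, and so on. The odd degree escapes to infinity, and it uses up one progression in doing so.

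Our first choice of $\psi$ shows that this is the general pattern. Let $u$ denote the number of odd entries of $D_p$. It is finite by Proposition \ref{structure}(1).

\begin{proposition}\label{odd}
We have $u+(s-q)\leq r$.
\end{proposition}

\begin{proof}
Fix a positive integer $L$. For odd $m$, put $\psi(m)=\max\{0,L-\log_p(m+1)\}$. For even $d$, put $\psi(d)=-1$ if $d\leq p^L$, and $\psi(d)=0$ otherwise.

We check \eqref{adm}. Let $m'=m+(p-1)d$. Since $d\leq m+1$, we have $m'+1\leq p(m+1)$, and hence $\psi(m')\geq\psi(m)-1$. This settles the case $d\leq p^L$. If $d>p^L$, then $m+1>p^L$, so both sides of \eqref{adm} vanish.

Now let $L\rightarrow\infty$. Each odd entry of $D_p$ or $D_0$ contributes $L+O(1)$ to \eqref{key}. The even entries of each infinite progression together contribute $-L+O(1)$. The finitely many remaining entries contribute $O(1)$. Thus
$$(u-r)L\leq(q-s)L+O(1),$$
and so $u-r\leq q-s$.
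\end{proof}

Our second choice of $\psi$ accounts for the even degrees.

\begin{proposition}\label{cost}
For $0<t<1$, we have $\prod_{d\in D_p}(1-t^{d+1})^{-1}\leq K(t)^r$.
\end{proposition}

\begin{proof}
Put $c(d)=-\log(1-t^{d+1})$ and $\gamma(d)=\sum_{j\geq0}c(2^jd)$. Both functions are positive and decreasing. For odd $m$, define
$$h(1)=c(2)+\gamma(2),\qquad h(m)=\gamma(m-1)\quad\text{for }m\geq3.$$
Then $h$ is also positive and decreasing, and $\kappa:=c(1)+h(1)$ is equal to $\log K(t)$.

We claim that if $m$ is odd, $d\geq 2$ is even, $|m-d|=1$, and $m'=m+(p-1)d$, then
\begin{equation}\label{hineq}
c(d)+h(m')\leq h(m).
\end{equation}
If $m=1$, then $d=2$ and $m'\geq3$, so the left side is at most $c(2)+\gamma(2)=h(1)$. If $m\geq3$, then $d\geq m-1$ and $m'\geq2m-1$, so the left side is at most $c(m-1)+\gamma(2m-2)=\gamma(m-1)$. This proves the claim.

Fix an odd integer $N$. Put $\psi(d)=c(d)$ for even $d\leq N$, put $\psi(m)=-h(m)$ for odd $m\leq N$, and let $\psi$ vanish above $N$. If $m'\leq N$, then \eqref{adm} is precisely \eqref{hineq}. If $m'>N$, we must show that $\psi(m)+\psi(d)\leq0$. This is clear when $d>N$. When $d\leq N$, we also have $m\leq N$ because $N$ is odd, and \eqref{hineq} gives $c(d)-h(m)\leq0$. So $\psi$ is admissible.

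We apply \eqref{key} and let $N\rightarrow\infty$; all the sums involved converge absolutely. The progression in $D_0$ which starts at $2b_j-2$ contributes at most $\gamma(2b_j-2)$, since $p\geq2$. Hence
$$\sum_{\substack{d\in D_p\\ d\text{ even}}}c(d)\;\leq\sum_{\substack{m\in D_p\\ m\text{ odd}}}h(m)+\sum_{j=1}^s\gamma(2b_j-2)-\sum_{i=1}^qh(2a_i-1).$$
For $i\leq q$, Theorem \ref{fh} gives $2b_i-2\geq2(2a_i-1)$. Since $\gamma(2m)\leq h(m)$ for every odd $m$, it follows that $\gamma(2b_i-2)\leq h(2a_i-1)$. Each of the other $s-q$ terms $\gamma(2b_j-2)$ is at most $\gamma(2)\leq\kappa$. Adding in the odd entries of $D_p$, we obtain
$$\sum_{d\in D_p}c(d)\leq\sum_{\substack{m\in D_p\\ m\text{ odd}}}\bigl(c(m)+h(m)\bigr)+(s-q)\kappa\leq(u+s-q)\kappa.$$
By Proposition \ref{odd}, this is at most $r\kappa$. Exponentiating completes the proof.
\end{proof}

\section{Bounds on Betti numbers}\label{bounds}

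We now deduce Theorems \ref{series} and \ref{main}, and then turn to the examples in Theorem \ref{examples}.

\subsection{Elliptic spaces}

\begin{proof}[Proof of Theorem \ref{series}]
Suppose first that $\F=\F_p$. The dimension of $H^2(X;\F_p)$ equals that of $H_1(\Omega X;\F_p)$, which is the multiplicity of $1$ in $D_p$. It is therefore at most $u$. Proposition \ref{odd}, the inequality $q\leq s$, and Proposition \ref{structure}(1) give $u\leq r\leq\cat X$. This proves (a). Part (b) follows from Propositions \ref{structure} and \ref{cost}, since $K(t)>1$.

Now suppose $\F=\Q$. The minimal model of $X$ has $q$ even generators, of degree at least $2$, and $s$ odd generators, of degree at least $3$. Hence $\dim H^2(X;\Q)\leq q$ and $P_X(t)\leq(1-t^2)^{-q}(1+t^3)^s$. As $q\leq s\leq\cat X$ and $(1+t^3)/(1-t^2)\leq K(t)$, both parts follow.
\end{proof}

From here on, we take $t=2/5$. Then
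$$\frac{1}{K(t)}\geq(1-t^2)(1-t^3)^2\Bigl(1-\sum_{i\geq5}t^i\Bigr)>0.735\cdot0.98>\frac57.$$
So, if $X$ is $\F$-elliptic and is homotopy equivalent to a CW complex of dimension at most $n$, Theorem \ref{series} gives
\begin{equation}\label{value}
P_X(2/5)\leq(7/5)^{n/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta_i=\dim H^i(M;\F)$. A simply connected manifold is orientable, so $\beta_i=\beta_{n-i}$. Since $x+x^{-1}\geq2$ for $x>0$,
\begin{equation}\label{duality}
\sum_i\beta_i\leq\sum_i\beta_i\,\frac{t^{i-n/2}+t^{n/2-i}}{2}=t^{-n/2}P_M(t).
\end{equation}
By \eqref{value}, the right side is at most $(5/2)^{n/2}(7/5)^{n/2}=(7/2)^{n/2}$.
\end{proof}

\subsection{Biquotients and double disk bundles}

A biquotient $B=G\bq H$ is the base of a principal bundle $H\rightarrow G\rightarrow B$, where $G$ and $H$ are compact Lie groups and we have divided $H$ by the ineffective kernel of its action. We do not assume that $G$ or $H$ is connected. The following fact is well known in the simply connected case.

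\begin{proposition}\label{biq}
The universal cover $\tilde B$ of a connected biquotient is $\F$-elliptic for every field $\F$.
\end{proposition}

\begin{proof}
The manifold $\tilde B$ has finitely generated homotopy groups, so it is homotopy equivalent to a finite complex. Let $Y=\Omega\tilde B$, which is the identity component of $\Omega B$. Let $\tilde G$ and $\tilde H$ be the universal covers of the identity components of $G$ and $H$. Each is homotopy equivalent to a compact simply connected Lie group.

Since $\pi_2(G)=\pi_2(H)=0$, passing to universal covers in the fibration sequence $\Omega G\rightarrow\Omega B\rightarrow H$ gives a fibration sequence $\Omega\tilde G\rightarrow\tilde Y\rightarrow\tilde H$. By Bott's theorem \cite{Bo}, the integral homology of $\Omega\tilde G$ is torsion free and has polynomial growth. The Serre spectral sequence now shows that $H_\ast(\tilde Y;\F)$ has polynomial growth.

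Finally, consider $\tilde Y\rightarrow Y\rightarrow K(\pi_2(B),1)$. The base may be taken to be a finite product of circles and infinite lens spaces, so its number of cells grows polynomially with the dimension. Hence $H_\ast(Y;\F)$ has polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Case (1) follows from Proposition \ref{biq} and Theorem \ref{main}.

In case (2), write $M=D_+\cup_LD_-$, where $D_\pm$ is a disk bundle over $B_\pm$. The fibers of $L\rightarrow B_\pm$ are spheres of positive dimension. So $\pi_1(L)\rightarrow\pi_1(B_\pm)$ is surjective, with cyclic kernel $C_\pm$. By van Kampen's theorem, $\pi_1(M)=\pi_1(L)/C_+C_-$, and therefore $\pi_1(L)=C_+C_-$. It follows that $\pi_1(B_\pm)$ is a quotient of $C_\mp$, so it is cyclic.

Let $V$ be a rank one local system of $\F$-vector spaces on $B=B_\pm$. A cyclic group has a classifying space with at most one cell in each dimension. The spectral sequence of the universal covering, Proposition \ref{biq}, and \eqref{value} then give, at $t=2/5$,
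$$\sum_i\dim H^i(B;V)\,t^i\leq\frac{P_{\tilde B}(t)}{1-t}\leq\frac53\Bigl(\frac75\Bigr)^{(n-2)/2}.$$
By the Thom isomorphism, $H^i(M,D_+;\F)\cong H^{i-k}(B_-;V)$, where $k\geq2$ is the rank of $D_-$ and $V$ is its orientation system. So the exact sequence of the pair $(M,D_+)$ gives
$$P_M(t)\leq(1+t^2)\cdot\frac53\Bigl(\frac75\Bigr)^{(n-2)/2}=\frac{29}{21}\Bigl(\frac75\Bigr)^{n/2}.$$
By \eqref{duality}, the total Betti number of $M$ is at most $\frac{29}{21}(7/2)^{n/2}$. This is less than $2^n$ for $n\geq5$, because $(29/21)^2<(8/7)^5$.

If $n\leq4$, then each of $B_\pm$ is a point, $S^1$, $S^2$, or $\mathbb{R}P^2$, and so has a cell structure with at most three cells. The same exact sequence bounds the total Betti number of $M$ by $6$, which suffices for $n=3$ and $n=4$. For $n=2$, we have $M=S^2$.
\end{proof}

\begin{thebibliography}{FHT3}

\bibitem[An]{An} D.~Anick, Hopf algebras up to homotopy, \textit{J. Amer. Math. Soc.} 2 (1989), 417--453.

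\bibitem[Bo]{Bo} R.~Bott, An application of the Morse theory to the topology of Lie-groups, \textit{Bull. Soc. Math. France} 84 (1956), 251--281.

\bibitem[Br1]{Br1} W.~Browder, Torsion in $H$-spaces, \textit{Ann. of Math.} 74 (1961), 24--51.

\bibitem[Br2]{Br2} W.~Browder, On differential Hopf algebras, \textit{Trans. Amer. Math. Soc.} 107 (1963), 153--176.

\bibitem[CE]{CE} H.~Cartan and S.~Eilenberg, \textit{Homological Algebra}, Princeton University Press, 1956.

\bibitem[DeV]{DeV} J.~DeVito, Rationally $4$-periodic biquotients, arXiv:1605.07694.

\bibitem[DGK]{DGK} J.~DeVito, F.~Galaz-Garc\'ia, and M.~Kerin, Manifolds that admit a double disk-bundle decomposition, arXiv:2008.10278.

\bibitem[FHLT]{FHLT} Y.~F\'elix, S.~Halperin, J.-M.~Lemaire, and J.-C.~Thomas, Mod $p$ loop space homology, \textit{Invent. Math.} 95 (1989), 247--262.

\bibitem[FHT1]{FHT1} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, Elliptic Hopf algebras, \textit{J. London Math. Soc.} 43 (1991), 545--555.

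\bibitem[FHT2]{FHT2} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, Elliptic spaces II, \textit{Enseign. Math.} 39 (1993), 25--32.

\bibitem[FHT3]{FHT3} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \textit{Rational Homotopy Theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem[FH]{FH} J.~Friedlander and S.~Halperin, An arithmetic characterization of the rational homotopy groups of certain spaces, \textit{Invent. Math.} 53 (1979), 117--133.

\bibitem[GKS]{GKS} S.~Goette, M.~Kerin, and K.~Shankar, Highly connected $7$-manifolds and non-negative sectional curvature, \textit{Ann. of Math.} 191 (2020), 829--892.

\bibitem[Gr]{Gr} M.~Gromov, Curvature, diameter and Betti numbers, \textit{Comment. Math. Helv.} 56 (1981), 179--195.

\bibitem[GH]{GH} K.~Grove and S.~Halperin, Contributions of rational homotopy theory to global problems in geometry, \textit{Publ. Math. IH\'ES} 56 (1982), 171--177.

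\bibitem[GWZ]{GWZ} K.~Grove, B.~Wilking, and W.~Ziller, Positively curved cohomogeneity one manifolds and $3$-Sasakian geometry, \textit{J. Differential Geom.} 78 (2008), 33--111.

\bibitem[GZ]{GZ} K.~Grove and W.~Ziller, Curvature and symmetry of Milnor spheres, \textit{Ann. of Math.} 152 (2000), 331--367.

\bibitem[Ha]{Ha} S.~Halperin, Universal enveloping algebras and loop space homology, \textit{J. Pure Appl. Algebra} 83 (1992), 237--282.

\bibitem[MM]{MM} J.~Milnor and J.~Moore, On the structure of Hopf algebras, \textit{Ann. of Math.} 81 (1965), 211--264.

\bibitem[Pa]{Pa} A.~V.~Pavlov, Estimates for the Betti numbers of rationally elliptic spaces, \textit{Siberian Math. J.} 43 (2002), 1080--1085.

\bibitem[RS]{RS} M.~Rothenberg and N.~Steenrod, The cohomology of classifying spaces of $H$-spaces, \textit{Bull. Amer. Math. Soc.} 71 (1965), 872--875.

\bibitem[To]{To} B.~Totaro, Cheeger manifolds and the classification of biquotients, \textit{J. Differential Geom.} 61 (2002), 397--451.

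\bibitem[Wie]{Wie} M.~Wiemeler, Torus actions, almost non-negative curvature and fundamental groups, arXiv:2608.27249.

\bibitem[Wi]{Wi} B.~Wilking, Nonnegatively and positively curved manifolds, \textit{Surveys in Differential Geometry} XI, International Press, 2007, 25--62.

\end{thebibliography}

\end{document}
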